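\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Os}{\mathbb O}
\newcommand{\Xs}{\mathbb X}
\newcommand{\sg}{\mathbf S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\GC}{\mathit{GC}}
\newcommand{\id}{\mathrm{id}}
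\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\colim}{colim}

\begin{document}
\title[Stable homotopy refinement]{An invariant stable homotopy refinement\\ of combinatorial link Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The combinatorial link Floer complex is known to be a link invariant over the integers. We lift this result to the sphere spectrum. To a grid diagram we attach a filtered spectrum with a circle action, whose Borel chain complex is the plus version of the grid complex with no marking blocked. We prove that its filtered homotopy type depends only on the link. One filtration level of its homotopy orbits is the knot Floer spectrum of Manolescu and Sarkar, and this proves their conjecture that the latter is a link invariant.
\end{abstract}
\maketitle

\section{Introduction}

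Link Floer homology can be computed from a grid diagram \cite{MOS}, and its invariance over $\Z$ has combinatorial proofs \cite{MOST,Ga}. Passing from $\Z/2$ to $\Z$ is a first step towards the stable homotopy refinement envisaged by Cohen, Jones and Segal \cite{CJS}. The aim of this paper is to construct such a refinement of the whole filtered complex and to prove that it is a link invariant.

We start with the setting, for which we refer to \cite{MOST,OSS}. A grid diagram $G$ of size $n$ is a torus cut into $n^2$ cells by $n$ horizontal and $n$ vertical circles. Every row and every column has one cell marked $O$ and another marked $X$. The diagram represents an oriented link with $\ell$ components, which we take to be ordered. We number the $O$'s so that $O_k$ lies on the $k$-th component for $k\le\ell$, and call $O_1,\dots,O_\ell$ the \emph{base markings}. The $k$-th component carries $n_k$ of the $O$'s. The row and the column through $O_i$ are denoted $H_i$ and $V_i$.

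A \emph{state} is a set of $n$ vertices, one on each horizontal and each vertical circle. The domains from a state $x$ to a state $y$ are $2$-chains, and they form a coset of the lattice of \emph{periodic domains}, which is spanned by the rows and columns. The index $\mu(D)$ of a domain is the sum of its average multiplicities at the points of $x$ and of $y$. It is additive, and rows and columns have index $2$. A domain $D\ge0$ has $\mu(D)\ge0$. Its index is $0$ only if $D=0$, and is $1$ exactly if $D$ is an empty rectangle; the lower left and upper right corners of the rectangle then belong to $x$. Write $\Os(D)=(O_1(D),\dots,O_n(D))$, and let $\Os_k(D)$ and $\Xs_k(D)$ be the total multiplicities at the $O$'s and the $X$'s of the $k$-th component. The Maslov and Alexander gradings satisfy
\[
M(x)-M(y)=\mu(D)-2\textstyle\sum_iO_i(D),\qquad A_k(x)-A_k(y)=\Xs_k(D)-\Os_k(D).
\]

A \emph{sign assignment} $\sg$ gives a sign to each empty rectangle. The product of the signs of two consecutive rectangles is $+1$ if they form a row and $-1$ if they form a column, and the two decompositions of any other nonnegative domain of index $2$ have opposite products. Sign assignments exist and are unique up to changing the signs of states \cite{MOST}. Gallais \cite{Ga} derived them from the spin extension of the symmetric group. The complex $\GC^-(G)$ is free over $\Z[U_1,\dots,U_n]$ on the states, and its differential counts an empty rectangle $r$ with weight $\sg(r)U^{\Os(r)}$.

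\begin{theorem}[\cite{MOST}, \cite{Ga}]\label{thm:old}
The Alexander-filtered quasi-isomorphism type of $\GC^-(G)$ over $\Z[U_1,\dots,U_\ell]$ is an invariant of the link.
\end{theorem}

To obtain spectra that are bounded below we use the plus version. The complex $\GC^+(G)$ has a $\Z$-basis of symbols $[x,j]$, with $x$ a state and $j\in\N^n$, and
\[
\partial[x,j]=\sum_{y}\sum_{r:x\to y}\sg(r)\,[y,j-\Os(r)],\qquad T_i[x,j]=[x,j-e_i].
\]
Here $r$ runs over empty rectangles, symbols with a negative entry are zero, and $T_i$ is the action of $U_i$. The degree of $[x,j]$ is $\gr[x,j]=M(x)+2|j|+n-1$. Its \emph{level} in the poset $\cP=\Z^\ell\times(\frac12\Z)^\ell$ is
\[
(j_1,\dots,j_\ell;\,s_1,\dots,s_\ell),\qquad s_k=A_k(x)+n_k-1+\textstyle\sum j_i,
\]
the last sum being over the $O_i$ on the $k$-th component. The constants $n-1$ and $n_k-1$ compensate for the shift of the plus complex under stabilization.

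Sarkar \cite[Chapter 3]{Sa} attached invariant stable homotopy types to the posets underlying the grid complexes of a knot in which the $X$'s are blocked. For the filtered theory, Manolescu and Sarkar \cite{MS} built a framed flow category whose realization $\cX(G)$ has as its chain complex the subcomplex $\{j_1=0\}$ of $\GC^+(G)$; in other words, $O_1$ is blocked. They proved that $\cX(G)$ depends only on the pair $(G,O_1)$, and left two problems \cite[Section 1]{MS}. They conjectured that the filtered homotopy type of $\cX(G)$ is a link invariant (see also \cite{MSS}). They also expected a refinement to exist when no marking is blocked. For the second problem, Tao \cite{T1,T2} computed obstruction groups and constructed a framed $1$-flow category, which suffices to define $Sq^2$ but does not give a spectrum.

We solve both problems. A \emph{filtered spectrum} is a functor from $\cP$ to spectra, and a filtered equivalence is an equivalence of functors. Circle actions are meant in the Borel sense, as functors on $BS^1$.

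\begin{theorem}\label{thm:main}
To a grid diagram $G$ one can associate a filtered spectrum $\cY(G)$ with an $S^1$-action, and homotopy classes of equivariant maps $U_k:\cY(G)\to\Sigma^{\C}\cY(G)$ lowering the level by $(e_k;e_k)$ for $1\le k\le\ell$, with the following properties.
\begin{enumerate}
\item The filtered chain complex of $\cX^+(G):=\cY(G)_{hS^1}$ is equivalent to $\GC^+(G)$, and $U_k$ induces $T_k$ through the Thom isomorphism.
\item If the filtration is forgotten, $\cY(G)$ is the sphere spectrum with trivial action. Thus $\cX^+(G)$ is a filtration of $\Sigma^\infty_+\C P^\infty$.
\item If $G$ and $G'$ represent the same link, there is a filtered equivariant equivalence $\cY(G)\simeq\cY(G')$ commuting with the $U_k$ up to homotopy.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:MS}
The Manolescu--Sarkar spectrum $\cX(G)$, with degrees and levels normalized as above, is filtered equivalent to the part $j_1\le0$ of $\cX^+(G)$. Its filtered homotopy type, together with the maps $U_2,\dots,U_\ell$ of \cite{MS}, is an invariant of the link. So are the hat version $j_1=\dots=j_\ell=0$ and its associated graded spectrum.
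\end{theorem}

We do not prove that these equivalences are independent of the chosen grid moves, and we do not exhibit two links that the spectra distinguish but the complexes do not.

The proof uses no moduli spaces until the final comparison. We give a variable to \emph{every} cell. The grid complex then has so few endomorphisms that a normalized lift to the sphere spectrum exists and is unique. The count of endomorphisms adapts the cancellation argument for complexes of positive domains in \cite[Section 3]{MS} and \cite{T1}, which have a precursor in \cite{MOT}. Curved Floer complexes with extra variables appear in \cite{Ze}, and our stabilization lemma is a combinatorial form of the quasi-stabilization formula of \cite{MO,Ze}. The form of Theorem~\ref{thm:main} is suggested by the Seiberg--Witten Floer spectrum \cite{Ma}.

Section~\ref{sec:alg} contains a lifting lemma and introduces the category over which we work. In Section~\ref{sec:complex} we define the complex, compute its endomorphisms and construct $\cY(G)$. Section~\ref{sec:inv} proves invariance, and Section~\ref{sec:MS} proves Theorem~\ref{thm:MS}.

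\section{Algebraic preliminaries}\label{sec:alg}

Let $\cE$ be a small $\infty$-category and $q:\cE\to B$ its groupoid completion. An \emph{$\cE$-module} is a functor from $\cE$ to spectra, and an \emph{$\cE$-complex} is a functor to the derived $\infty$-category of $\Z$. We write $\Hom$ for mapping spectra or complexes, and $f_!$ for left Kan extension along $f$. Put $\loc=q_!$. This functor takes values in local systems on $B$, preserves connectivity, and commutes with change of coefficients.

``Bounded below'' always means uniformly over $\cE$. A \emph{lift} of a complex $C$ is a bounded below module $\cZ$ with an equivalence $\Z\otimes\cZ\simeq C$. By the Hurewicz theorem, a map of bounded below modules is an equivalence if its linearization is.

\begin{definition}
A pair $(C,C')$ of bounded below $\cE$-complexes is \emph{rigid} if the map $\Hom(C,C')\to\Hom(\loc C,\loc C')$ is an equivalence.
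\end{definition}

\begin{lemma}\label{lem:lift}
\begin{enumerate}
\item If $(C,C')$ is rigid and $\cZ,\cZ'$ are lifts of $C,C'$, then the map $\Hom(\cZ,\cZ')\to\Hom(\loc\cZ,\loc\cZ')$ is an equivalence.
\item If $(C,C)$ is rigid and $\loc C$ is the constant system $\Z$ on a connected $B$, then $C$ has a lift $\cZ$ such that $\loc\cZ$ is the constant system $\Sph$. This lift is unique up to equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\Sph_k=\tau_{\le k}\Sph$ and $\pi_k=\pi_k\Sph$. As $\cZ'$ and $\loc\cZ'$ are bounded below, they are the limits of their tensor products with the $\Sph_k$. The resulting tower for $\Hom(\cZ,\cZ')$ has layers $\Hom(C,C'\otimes_\Z\pi_k)[k]$, and similarly after applying $\loc$. Each $\pi_k$ has a finite free resolution of finite rank, so $\loc$ is an equivalence on each layer. The same argument applies to modules over the ring $\Lambda_k=\Z\oplus\pi_k[k+1]$.

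(2) We construct bounded below $\Sph_k$-linear modules $\cZ_k$, with trivializations $\loc\cZ_k\simeq\Sph_k$, compatible under base change and starting with $\cZ_0=C$. There is a pullback square of $E_\infty$-rings $\Sph_k=\Sph_{k-1}\times_{\Lambda_k}\Z$ \cite[Corollary 7.4.1.28]{HA}. By \cite[Theorem 16.2.0.2]{SAG}, a connective $\Sph_k$-module is the same as a pair of connective modules over $\Sph_{k-1}$ and $\Z$ with an equivalence between their base changes to $\Lambda_k$. This remains true for any fixed lower bound, and for functors on $\cE$ or on $B$.

The base changes of $\cZ_{k-1}$ and of $C$ to $\Lambda_k$ both reduce to $C$ over $\Z$, and both have localization identified with $\Lambda_k$. By (1) over $\Lambda_k$, the identity of this local system comes from an equivalence between them. Gluing along it gives $\cZ_k$ and its trivialization. The connectivity of the maps $\cZ_k\to\cZ_{k-1}$ tends to infinity, so $\cZ=\lim\cZ_k$ satisfies $\Sph_k\otimes\cZ\simeq\cZ_k$ and $\loc\cZ\simeq\Sph$.

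Given two such lifts, an equivalence of their localizations comes by (1) from a map. Its linearization is $\pm\id_C$ by rigidity, so it is an equivalence.
\end{proof}

We now attach a category to a grid diagram. Let $\cQ$ be the set of cells and $R=\Z[z_c:c\in\cQ]$. A $2$-chain $D$ has a Laurent monomial $z^D$, and we also write $H_i,V_i$ for the monomials of a row and a column. Put
\[
\Gamma=\Z^{\cQ}/\langle H_i-V_i:1\le i\le n\rangle .
\]
The multiplicities $O_i$ and $\Xs_k$ are well defined on $\Gamma$.

Let $J=\{(s,t)\in\mathbb R_{\ge0}^2:s+t\in\N\}$. This commutative monoid is a free $\N^2$-CW complex with one $0$-cell and one $1$-cell, and the sum $J\to\N$ is a homotopy equivalence. Define the commutative topological monoid
\[
\cN=\N^{\cQ}\times_{\N^{2n}}J^n,
\]
where the generators of the $i$-th copy of $\N^2$ act on $\N^\cQ$ by adding $H_i$ and $V_i$. Informally, $\cN$ consists of the nonnegative $2$-chains, with a path from $H_i$ to $V_i$ adjoined for each $i$. It is graded by $\Gamma$, its addition is cellular, and its algebra of cellular chains is the Koszul algebra
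\[
K=R\otimes\Lambda[\theta_1,\dots,\theta_n],\qquad d\theta_i=H_i-V_i .
\]
Here $R$ is in homological degree $0$, and $\theta_i$ has homological degree $1$ and $\Gamma$-degree $H_i$.

Let $\cE$ be the category whose objects are the elements of $\Gamma$ and whose space of morphisms $\gamma\to\gamma'$ is $\cN_{\gamma'-\gamma}$. Cellular chains model $\Z\otimes\Sigma^\infty_+$ multiplicatively, and naturally in cellular maps. So $\cE$-complexes are $\Gamma$-graded dg $K$-modules, up to quasi-isomorphism. The functor $\loc$ inverts the $z_c$; in particular it replaces $H_*(C)$ by $H_*(C)[z_c^{-1}:c\in\cQ]$. For $\delta\in\Gamma$ we write $C\langle\delta\rangle(\gamma)=C(\gamma-\delta)$. Multiplication by $H_i$ identifies $\loc C\langle H_i\rangle$ with $\loc C$, and the same holds for modules.

For $1\le p\le n$, let $\iota_p:\cE_p\to\cE$ be the full subcategory on the objects with $O_p(\gamma)=0$. Its morphisms form the submonoid $\cN_p$ built without the cell $O_p$ and the $p$-th copy of $J$. The chain algebra $K_p$ of $\cN_p$ is generated by the $z_c$ with $c\ne O_p$ and the $\theta_i$ with $i\ne p$.

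\begin{lemma}\label{lem:monoid}
\begin{enumerate}
\item The groupoid completion $B$ of $\cE$ is a $K(\Z,2)$.
\item The groupoid completion of $\cE_p$ is contractible.
\item The homology of $K_p$ is concentrated in degree $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $J^n$ is free over $\N^{2n}$, the monoid $\cN$ is the homotopy pushout of $\N^\cQ\leftarrow\N^{2n}\to\N^n$ in $E_\infty$-monoids. Its group completion is therefore the cofibre of the map $\Z^n\to\Z^\cQ$, $e_i\mapsto H_i-V_i$. The cokernel is $\Gamma$, and the kernel is generated by $(1,\dots,1)$. Now $B$ is the homotopy quotient of $\Gamma$ by $\cN$, that is, the universal cover of $B\cN$. This gives (1). For $\cN_p$ the kernel is zero and the cokernel is $\{O_p=0\}\subset\Gamma$, which gives (2).

For (3), weight a monomial by its total degree in the cells of the row $H_p$. For $i\ne p$ the leading term of $H_i-V_i$ is $-V_i$. These monomials involve disjoint sets of variables, so they form a regular sequence, and hence so do the $H_i-V_i$.
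\end{proof}

\section{The chain complex and its lift}\label{sec:complex}

On the free $R$-module generated by the states, put $\partial x=\sum_{y}\sum_{r:x\to y}\sg(r)z^ry$. The axioms of a sign assignment say exactly that
\[
\partial^2=W:=\textstyle\sum_i(H_i-V_i).
\]
Let $C=C(G)$ be the free $K$-module on the symbols $[x,j]$, $j\in\N^n$, in homological degree $\gr[x,j]$, with
\begin{equation}\label{eq:d}
d[x,j]=\sum_y\sum_{r:x\to y}\sg(r)z^r[y,j-\Os(r)]-\sum_i\theta_i[x,j-e_i].
\end{equation}
The first sum contributes $\sum_i(H_i-V_i)T_i$ to $d^2$, and this cancels against the terms $d\theta_i$. So $d^2=0$.

Fix a state $x_0$. For $j\in\Z^n$, let $\deg[x,j]\in\Gamma$ be the class of a domain $D$ from $x$ to $x_0$ with $\Os(D)=j$. It is well defined because the periodic domains with $\Os=0$ are spanned by the $H_i-V_i$. With this grading $C$ is a bounded below $\cE$-complex. Changing $x_0$ translates the grading, and changing $\sg$ changes the signs of generators; neither affects what follows.

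Let $\varphi:\Gamma\to\cP$ be the affine map with linear part $(O_1,\dots,O_\ell;\Xs_1,\dots,\Xs_\ell)$ that sends $\deg[x,j]$ to the level of $[x,j]$. It is a functor $\cE\to\cP$. The functor $\varphi_!$ sends a free module on a generator of degree $\gamma$ to a copy of $\Z$ entering at level $\varphi(\gamma)$. Hence
\begin{equation}\label{eq:push}
\varphi_!C\simeq\GC^+(G),
\end{equation}
by setting $z_c=1$ and $\theta_i=0$.

The restriction $\widehat C_p=\iota_p^*C$ is the free $K_p$-module on the symbols with $j_p=0$. There is an exact sequence
\begin{equation}\label{eq:ses}
0\to\iota_{p!}\widehat C_p\to C\xrightarrow{\,T_p\,}C\langle H_p\rangle[2]\to0 .
\end{equation}
Put $\Omega_p=H_pT_p:C\to C[2]$, and let $\kappa:\mathrm{pt}\to B$ be a base point.

\begin{lemma}\label{lem:loc}
We have $\colim\widehat C_p\simeq\Z$, and $\loc C$ is the constant system $\Z$. The fibre of $\loc\Omega_p$ is $\kappa_!\Z$, and $\kappa_!\Z\to\loc C$ is an isomorphism on $H_0$. The class $e\in H^2(B)$ of $\loc\Omega_p$ is a generator and does not depend on $p$.
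\end{lemma}

\begin{proof}
The homology of $\GC^-(G)$ is $\Z[U]$, generated in degree $0$, and the $U_i$ are all homotopic and act as $U$ \cite{MOST}. The complex $\colim\widehat C_p$ is the tensor product of $\GC^-(G)$ with $\Z[\N^{n-1}]$, shifted by $n-1$. On $\Z[\N^{n-1}]$ the variable $U_p$ acts as $0$ and the other $U_i$ act as $T_i$. So its homology is computed by the Koszul complex of the $T_i$, $i\ne p$, on $\Z[\N^{n-1}]$. This has homology $\Z$, in degree $-(n-1)$ before the shift. The first claim follows.

By Lemma~\ref{lem:monoid}(2) we get $\loc\iota_{p!}\widehat C_p\simeq\kappa_!\Z$, whose stalk is $C_*(\Omega B)=C_*(S^1)$. The $R$-linear operator $\partial/\partial\theta_p$ on $C$ has anticommutator $-T_p$ with $d$. Hence $T_p$ vanishes on homology, and \eqref{eq:ses} gives exact sequences
\[
0\to H_{k-1}(\loc C)\to H_k(S^1)\to H_k(\loc C)\to0 .
\]
So $H_k(\loc C)$ is both a quotient of $H_k(S^1)$ and a subgroup of $H_{k+1}(S^1)$. It vanishes for $k\ne0$ and is $\Z$ for $k=0$. As $B$ is simply connected, $\loc C$ is constant.

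The cone of multiplication by $e$ on $C^*(B)$ is $\Hom(\kappa_!\Z,\Z)=\Z$, so $e$ is a generator. Its cap product on $H_*(B)=H_*(\GC^+(G))$ is $T_p$, which does not depend on $p$.
\end{proof}

\subsection*{A criterion for rigidity}
We will need the criterion twice. Let $G'$ be $G$, or a diagram obtained from $G$ by a commutation of two columns. In the second case we identify the cells of $G'$ with those of $G$ by exchanging the two columns. This matches markings, rows and columns, so $C'=C(G')$ is a complex over the same category $\cE$. We allow any translate $\deg'$ of its grading with $\Os(\deg'[y,k])=k$.

Let $\Pi(x,y)$ be the set of $2$-chains representing $\deg[x,j]-\deg'[y,k]$ for some $j,k\in\Z^n$. It is a coset of the periodic domains. A $\Gamma$-homogeneous $K$-linear map $C\to C'$ is given by the coefficients of the terms
\[
[x,\,k+\Os(P)+e_I]\longmapsto z^P\theta_I[y,k],
\]
where $0\le P\in\Pi(x,y)$, $I\subset\{1,\dots,n\}$, $e_I=\sum_{i\in I}e_i$ and $k\in\N^n$. The degree of this term is $-\frac2n\sum_cP(c)-|I|$ plus a constant depending on $(x,y)$. So $\Hom(C,C')$ is bounded above. In each degree it is a \emph{finite} sum, indexed by quadruples $(x,y,P,I)$, of copies of the group $\cF$ of all functions $\N^n\to\Z$. Up to signs, its differential has four kinds of terms:
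\begin{enumerate}
\item[(i)] add to $P$ an empty rectangle of $G$ ending at $x$, acting as the identity on $\cF$;
\item[(ii)] add to $P$ an empty rectangle of $G'$ starting at $y$, acting as a shift on $\cF$;
\item[(iii)] remove $i$ from $I$, and add $H_i$ or $V_i$ to $P$;
\item[(iv)] add $i$ to $I$, acting on $\cF$ by $(\Delta_if)(k)=f(k+e_i)-f(k)$.
\end{enumerate}

Choose a row $H_p$ and call it row $0$. Precomposition with $\Omega_p$ adds $H_p$ to $P$. It is injective, and its cokernel $N$ is spanned by the quadruples in which $P$ has a zero in row $0$. Let $b$ be the vector of entries of $P$ in row $0$. For each such vector $b$, choose a \emph{cut column} in which $b$ vanishes.

We filter $N$ three times. First filter by the sum of the entries of $b$. The graded complex splits according to $b$. Next filter each summand by $|I|$ plus twice the sum of the entries of $P$ in the cut column. This removes the terms (iii) and (iv), and leaves only rectangles missing both row $0$ and the cut column. Such rectangles of $G'$ generate a partial order on the states $y$, since a periodic domain vanishing on a row and a column is zero. Filtering by this order removes (ii). All three filtrations are finite in each degree.

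What remains is a sum of complexes $\cF\otimes\mathcal B$, and we call the $\mathcal B$ \emph{blocks}. A block is specified by $y$, by $I$, and by nonnegative entries of $P$ in row $0$ and the cut column. These entries determine one chain $P_x\in\Pi(x,y)$ for each state $x$. The block has as basis the states with $P_x\ge0$, and its differential is (i). Call a column other than the cut column \emph{redundant} for the block if, for every $x$, nonnegativity of $P_x$ outside that column implies $P_x\ge0$. Define redundant rows other than row $0$ in the same way.

\begin{lemma}\label{lem:criterion}
\begin{enumerate}
\item A block with a redundant row or column is acyclic.
\item Suppose that there are states $x_*,y_*$ such that the only blocks that are not acyclic are, for each $I$, one block with single basis element $(x_*,y_*,0,I)$. Suppose that $\Phi:C\to C'$ is a chain map whose coefficient at $(x_*,y_*,0,\varnothing)$ is the constant function $\pm1$, and that $\loc\Phi$ is an equivalence. Then $(C,C')$ is rigid.
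\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a redundant column. Exchanging the heights of the points of $x$ on its two boundary circles is a free involution on states. Two states in an orbit are joined by exactly one rectangle that lies in the column and misses row $0$. Their chains $P_x$ agree outside the column, so either both or neither belong to the block. Filter the block by the sum of the entries outside the column. The graded complex is a sum of complexes $\Z\xrightarrow{\pm1}\Z$. Rows are treated in the same way.

(2) The terms (i)--(iii) never produce $P=0$. So projection to the quadruples $(x_*,y_*,0,I)$ is a chain map from $N$ to the Koszul complex of the $\Delta_i$ on $\cF$. Its kernel is filtered by acyclic complexes; the blocks are finite complexes of free groups, so they stay acyclic after tensoring with $\cF$. The Koszul complex is the cellular cochain complex of the orthant $[0,\infty)^n$. Hence $N\simeq\Z$, generated by $\Phi$.

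By Lemma~\ref{lem:loc}, the cone of precomposition with $\Omega_p$ on $\Hom(\loc C,\loc C')$ is $\Hom(\kappa_!\Z,\loc C')\simeq\Z$, and it is generated by the image of $\loc\Phi$. So $\Omega_p$ acts invertibly on the homology of the cone of $\Hom(C,C')\to\Hom(\loc C,\loc C')$. That homology is bounded above and $\Omega_p$ lowers degrees by $2$, so it is zero.
\end{proof}

To apply the criterion we use coordinates. Number rows and columns by $0,\dots,n-1$ and circles by $1,\dots,n$, so that column $j$ is just to the right of the vertical circle $j$ and row $i$ is just above the horizontal circle $i$, modulo $n$. A state is a permutation, $x(t)$ being the height of its point on the vertical circle $t$. Put
\[
r_x(i,j)=\#\{t\le j:x(t)\le i\}\qquad(0\le i,j\le n).
\]
This function increases by $0$ or $1$ at each step in $i$ or $j$, and $r_x-r_y$ is the domain from $x$ to $y$ vanishing on row $0$ and column $0$. For $1\le j\le n-1$ we have
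\begin{equation}\label{eq:descent}
r_x(i,j)\ge\max\bigl(r_x(i,j-1),\,r_x(i,j+1)-1\bigr),
\end{equation}
with equality for all $i$ if $x(j)>x(j+1)$.

\begin{proposition}\label{prop:rigid}
The pair $(C,C)$ is rigid over $\cE$, and $(\widehat C_p,\widehat C_p)$ is rigid over $\cE_p$.
\end{proposition}

\begin{proof}
Here $\Pi(x,y)$ is the set of domains. For $b\ne0$, choose the cut column so that $b$ is positive in the next column. For $b=0$, choose any. Number the cut column $0$. In a block,
\[
P_x(i,j)=r_x(i,j)-r_y(i,j)+a_i+b_j,\qquad a_i,b_j\ge0,\quad a_0=b_0=0 .
\]
If $b\ne0$, then $P_x(i,1)\ge P_x(i,0)$, so column $1$ is redundant. If $b=0$ and $a\ne0$, let $i$ be least with $a_i>0$. Then $P_x(i,j)\ge P_x(i-1,j)$, so row $i$ is redundant. If $a=b=0$ and $y(j)>y(j+1)$, then column $j$ is redundant by \eqref{eq:descent}. The remaining case is $a=b=0$ and $y=\id$. As $r_x\le r_\id$, the block then consists of $x=\id$, with $P=0$. So Lemma~\ref{lem:criterion} applies with $\Phi=\id$.

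The complex $\Hom(\widehat C_p,\widehat C_p)$ has the same description as $N$, with the restrictions $O_p(P)=0$, $p\notin I$ and $k_p=0$. Its blocks are among those just examined. So it is $\Z$, generated by the identity. By Lemmas~\ref{lem:monoid}(2) and~\ref{lem:loc}, this is rigidity.
\end{proof}

\subsection*{The spectrum}
Identify $B$ with $BS^1$ so that the universal line bundle $\xi$ has Euler class $e$.

\begin{definition}
Let $\cZ(G)$ be the lift of $C(G)$ with $\loc\cZ(G)\simeq\Sph$, given by Lemma~\ref{lem:lift}, Lemma~\ref{lem:loc} and Proposition~\ref{prop:rigid}. Define $\cY(G)$ to be its left Kan extension along $(\varphi,q):\cE\to\cP\times BS^1$.
\end{definition}

Then $\cX^+(G)=\varphi_!\cZ(G)$, which has chain complex $\GC^+(G)$ by \eqref{eq:push}. The colimit of $\cY(G)$ over $\cP$ is $\loc\cZ(G)\simeq\Sph$. To define the maps $U_i$, let $S^\xi$ denote the sphere bundle of $\xi$, and also its pullback to $\cE$.

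\begin{lemma}\label{lem:U}
Let $(C,C')$ be rigid, $\cZ=\cZ(G)$ and $\cZ'=\cZ(G')$. Then $\loc$ induces a bijection
\[
\pi_0\Hom(\cZ,\cZ'\langle H_i\rangle\otimes S^\xi)\to\pi_0\Hom(\loc\cZ,\loc\cZ'\otimes S^\xi).
\]
The same holds after linearization.
\end{lemma}

\begin{proof}
Put $\mathcal T=\cZ'\langle H_i\rangle\otimes S^\xi$. It is a lift of $C'\langle H_i\rangle[2]$, and it vanishes on $\cE_i$. Let $\cZ^0=\iota_{i!}\iota_i^*\cZ$ and $\cZ^1=\cZ/\cZ^0$. By \eqref{eq:ses}, $\cZ^1$ lifts $C\langle H_i\rangle[2]$. We have $\Hom(\cZ^0,\mathcal T)=0$, so by Lemma~\ref{lem:lift}(1)
\[
\Hom(\cZ,\mathcal T)\simeq\Hom(\cZ^1,\mathcal T)\simeq\Hom(\loc\cZ^1,\loc\mathcal T).
\]
The cofibre of the map from here to $\Hom(\loc\cZ,\loc\mathcal T)$ is $\Hom(\loc\cZ^0,\loc\mathcal T)$. By Lemma~\ref{lem:loc}, $\colim\iota_i^*\cZ$ is a sphere, so $\loc\cZ^0\simeq\kappa_!\Sph$. The cofibre is thus $\Sigma^2\Sph$, whose $\pi_0$ and $\pi_1$ vanish. Over $\Z$ the cofibre is $\Z[2]$.
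\end{proof}

Define $U_i:\cZ(G)\to\cZ(G)\langle H_i\rangle\otimes S^\xi$ to be the homotopy class whose localization is induced by the zero section $S^0\to S^\xi$. Its linearization is $T_i$, since both localize to $e$. For $k\le\ell$, the linear part of $\varphi$ takes $H_k$ to $(e_k;e_k)$, so pushing $U_k$ forward gives the map in Theorem~\ref{thm:main}. This proves parts (1) and (2) of that theorem.

\section{Properties of the spectrum: invariance}\label{sec:inv}

Everything has been defined on the torus, so cyclic permutations change nothing. Two other moves are needed. A \emph{commutation} exchanges two adjacent columns whose markings lie in four different rows and are not interleaved. A \emph{row splitting} replaces a row by two adjacent rows, one keeping its $O$ and the other its $X$, and inserts a new column anywhere. The new column has a new $X$ in the row of the old $O$ and a new $O$ in the row of the old $X$. Both moves have versions with rows and columns exchanged. Base markings are carried along, so the new $O$ of a splitting is not a base marking.

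\begin{lemma}\label{lem:moves}
Two grid diagrams of the same link, with any choices of base markings, are related by commutations, splittings and inverse splittings.
\end{lemma}

\begin{proof}
Ignoring base markings, the diagrams are related by commutations and (de)stabilizations \cite{Cr,Dy}, \cite[Theorem 3.1.9]{OSS}, and a stabilization is a splitting. It is therefore enough to show that a base marking can be moved to the next $O$ on its component. We can then move it away before any destabilization that would delete it, and put it in place at the end.

Let $O,X$ share a row and $X,O'$ a column. Let $G_1$ be the splitting of that row with the new column next to the column of $O$, and call the new marking $O''$. Then $G_1$ is also a column splitting of $G$ in which $O''$ plays the role of the old marking $O$. So $(G,O)$ is related to $(G_1,O'')$. Commute the new column, whose markings are in adjacent rows, until it is next to the column of $X$. The result is a splitting of the column of $X$ and $O'$, whose new row contains $O''$. Commute that row until it is next to the row of $O'$. The result is a row splitting of $G$ in which $O''$ plays the role of $O'$. So $(G_1,O'')$ is related to $(G,O')$.
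\end{proof}

We treat column commutations and row splittings. The other two moves are handled by the same arguments with rows and columns exchanged, since the overall sign of $W$ plays no role.

\subsection*{Commutation}
Let $G'$ be obtained by exchanging columns $0$ and $1$ of $G$. Choose row $0$ to contain a marking of column $0$, in such a way that going up from it we meet both markings of column $1$ before the other marking of column $0$. Regard the two diagrams as having the same circles, states and sign assignment. If $\tau$ denotes the exchange of columns $0$ and $1$ in a $2$-chain, then under our identification of cells $\partial'x=\sum\sg(r)z^{\tau r}y$. Let $V^0,V^1$ be the two columns.

For a state $x$, let $E_x$ be the $2$-chain made of the cells $(i,0)$ with $0<i<x(1)$ and the cells $(i,1)$ with $x(1)\le i<n$. For a rectangle $r$ from $x$ to $y$, put $\chi(r)=r(0,0)-r(0,1)\in\{-1,0,1\}$. Then
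\begin{equation}\label{eq:E}
r+E_y=\tau r+E_x+\chi(r)(V^0-V^1).
\end{equation}
Indeed, this holds with $\chi=0$ for the domain $r_x-r_y$, by inspection of columns $0$ and $1$, and $r$ differs from that domain by rows and columns. Let $E$ be the diagonal operator $x\mapsto z^{E_x}x$, and put
\[
\Psi=\frac{E\partial-\partial'E}{V^0-V^1}.
\]
Since $\partial^2=\partial'^2=W$, we have $\partial'\Psi+\Psi\partial=0$. By \eqref{eq:E},
\begin{equation}\label{eq:Psi}
\Psi x=\sum_y\sum_{r:x\to y}\chi(r)\,\sg(r)\,z^{P_r}y ,
\end{equation}
where $P_r=\tau r+E_x-V^1$ if $\chi(r)=1$, and $P_r=\tau r+E_x-V^0$ if $\chi(r)=-1$. In both cases $P_r$ equals $r$ outside the two columns. Inside them it consists of the cells $(i,0)$ with $0<i<\min(x(1),y(1))$ and the cells $(i,1)$ with $\max(x(1),y(1))\le i<n$. In particular $P_r\ge0$.

Draw the commuted circle so that the corner of the pentagons of \cite{MOST,Ga} lies in row $0$, just above the marking of column $0$. The rectangles with $\chi=1$ and $\chi=-1$ are then the straightenings of the left and the right empty pentagons. A pentagon contains a marking of column $0$ exactly when its side runs up from the corner past that marking. It contains a marking of column $1$ exactly when its side runs down past it. So it has the same multiplicities at the markings as $P_r$.

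Setting $z_{O_i}=U_i$ and the other variables equal to $1$ therefore turns $x\mapsto(-1)^{M(x)}\Psi x$ into the signed pentagon map $\GC^-(G)\to\GC^-(G')$. We use the following facts about that map (\cite[Sections 3 and 4]{MOST}, \cite[Section 4]{Ga}). It is a filtered homotopy equivalence over $\Z[U_1,\dots,U_n]$. It preserves the Maslov grading, and each pentagon changes $A_k$ by its multiplicities $\Xs_k-\Os_k$, just as a rectangle does.

Grade $C'=C(G')$ so that $\Pi(x,y)$ is the coset containing $r_x-r_y+E_y$. This is consistent by \eqref{eq:E}. The facts just quoted show that $\varphi$ also computes the levels of $C'$, and that
\[
\Phi[x,j]=(-1)^{M(x)}\sum_y\sum_{r:x\to y}\chi(r)\,\sg(r)\,z^{P_r}[y,j-\Os(P_r)]
\]
is a degree $0$ map of $\cE$-complexes $C\to C'$ such that $\varphi_!\Phi$ is a filtered equivalence. The map $\loc\Phi$ is an endomorphism of the constant system $\Z$ inducing an equivalence on colimits, so it is an equivalence.

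\begin{proposition}\label{prop:comm}
The pair $(C,C')$ is rigid.
\end{proposition}

\begin{proof}
Write $\epsilon_x(i)=r_x(i,1)\in\{0,1\}$. A chain $P\in\Pi(x,y)$ with entries $b_j$ in row $0$ has the following form, for $1\le i\le n-1$ and some integers $a_i$:
\begin{align*}
P(i,0)&=1-\epsilon_y(i)+a_i+b_0,\\
P(i,1)&=\epsilon_x(i)+a_i+b_1,\\
P(i,j)&=r_x(i,j)-r_y(i,j)+a_i+b_j\qquad(2\le j\le n-1).
\end{align*}

\emph{Case 1: $b_0>0$.} If $b_1=0$, cut at column $1$. Then $P(i,0)\ge P(i,1)$, so column $0$ is redundant. Otherwise cut at the largest $j$ with $b_j=0$, so that $j\ge2$. If $j<n-1$, then $P(i,j+1)\ge P(i,j)$. If $j=n-1$, then $P(i,0)\ge P(i,n-1)$, because $|r_x-r_y|\le1$ in column $n-1$. In each case the column after the cut is redundant.

\emph{Case 2: $b_0=0$.} Cut at column $0$. A block fixes $y$ and the integers $a_i\ge\epsilon_y(i)-1$. For $j\ge1$, the quantity $P(i,j)-a_i$ changes by at most $1$ between adjacent rows in $\{1,\dots,n-1\}$. So if $a_i>a_{i'}$ for two such rows, row $i$ is redundant. We may thus assume that all $a_i$ equal one integer $a\ge-1$. If $a\ge0$, column $1$ is redundant. If $a=-1$, then $\epsilon_y(i)=0$ for $i<n$, so $y(1)=n$, column $0$ of $P$ is zero, and
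\[
P(i,j)=r_x(i,j)-r_y(i,j)-1+b_j\qquad(1\le i,j\le n-1).
\]
Suppose that $b\ne0$, and let $j$ be least with $b_j>0$. If $j=1$, then $P(i,1)\ge0$ automatically, and if $j>1$, then $P(i,j)\ge P(i,j-1)$. So column $j$ is redundant.

Finally let $b=0$. The condition at $(1,n-1)$ shows that the block is empty unless $y(n)=1$. If $y(j)>y(j+1)$ for some $2\le j\le n-2$, column $j$ is redundant by \eqref{eq:descent}. This leaves the transposition $y=(1\;n)$, for which $r_y=r_\id-1$ when $1\le i,j\le n-1$. Its block consists of $x=\id$, with $P=0$.

The cell $(0,0)$ is an empty rectangle $r$ from $\id$ to $(1\;n)$ with $\chi(r)=1$ and $P_r=0$. So the corresponding coefficient of $\Phi$ is $\pm1$, and Lemma~\ref{lem:criterion} applies.
\end{proof}

By Lemma~\ref{lem:lift}(1), there is a map $f:\cZ(G)\to\cZ(G')$ whose localization is an equivalence. By rigidity its linearization is $\pm\Phi$. It commutes with the $U_i$ up to homotopy by Lemma~\ref{lem:U}, because both composites have the same localization. The cone of the induced map $\cY(G)\to\cY(G')$ is bounded below at each level, and its homotopy orbits have no homology since $\varphi_!\Phi$ is an equivalence. The lowest nonzero homotopy group of a bounded below spectrum survives in its $S^1$-homotopy orbits, so the cone is zero. This proves invariance under commutation.

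\subsection*{Stabilization}
Let $G'$ be obtained by splitting the row of $G$ that contains $O_a$ and a marking $X$. Call the new markings $O_{n+1}$ and $X'$. The row $H'_a$ contains $O_a$ and $X'$, the row $H'_{n+1}$ contains $O_{n+1}$ and $X$, and the new column is $V'_{n+1}$. Let $\alpha$ be the circle between the two rows.

Let $R'$ be the polynomial ring of $G'$ with the variables of the unmarked cells of the new column set equal to $1$. Let $u,v$ be the variables of $O_{n+1},X'$, and write $H'_a=hv$ and $H'_{n+1}=h'u$; also $V'_{n+1}=uv$. Embed $R$ in $R'$ by sending each cell of the split row to the product of its two halves. Then $H_a=hh'$, and the operator $\partial'$ of $G'$ has square
\[
W'=W-(u-h)(v-h').
\]
A state $x$ of $G$ gives two states $x^0,x^1$ of $G'$, each having a point where $\alpha$ meets the boundary of the new column. We label them so that the rectangle in the new column from $x^0$ to $x^1$ has monomial $u$. The one from $x^1$ to $x^0$ then has monomial $v$. All the $x^0$ contain the same vertex $c_0$ of $\alpha$.

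\begin{lemma}\label{lem:stab}
The free $R'$-module on the states of $G'$ has a homogeneous, $\partial'$-invariant, contractible submodule, complementary to the span of the $x^0$ and $x^1$. After changing the signs of some basis elements, the operator induced on the quotient is
\[
x^0\mapsto(\partial x)^0+(u-h)x^1,\qquad x^1\mapsto-(\partial x)^1-(v-h')x^0 .
\]
\end{lemma}

\begin{proof}
Say that a matrix entry has index $m$ if it is an integer combination of monomials of domains of index $m$ between the corresponding states. The states not of the form $x^0$ or $x^1$ come in pairs, joined by a rectangle in the new column with monomial $1$. These are the only rectangles with monomial $1$. Let $F$ and $F'$ be the spans of their sources and of their targets. The component $F\to F'$ of $\partial'$ is $\Theta_0+\Theta_1$, where $\Theta_0$ is a signed bijection of bases and $\Theta_1$ has no constant terms.

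Give $u,v$ weight $1$, the other cells of the two split rows weight $1/n$, and the remaining variables weight $2/n$. Every row and column has weight $2$, so the weight of a domain of index $0$ depends only on its ends. The entries of $(\Theta_0^{-1}\Theta_1)^m$ have index $0$ and polynomial degree at least $m$, so they vanish for large $m$. Thus $\Theta_0+\Theta_1$ is invertible, with inverse of index $-1$.

It follows that $F\oplus\partial'F$ is complementary to the span of the $x^0$ and $x^1$. It is $\partial'$-invariant since $\partial'^2=W'$, and it is contracted by the map sending $\partial'w$ to $w$ and $w$ to $0$, for $w\in F$. The operator $\bar\partial$ on the quotient has square $W'$ and polynomial entries of index $1$. We show that this determines it.

Recover $G$ from $G'$ by erasing $\alpha$ and the vertical circle through $c_0$. A domain $D$ of $G$ from $x$ to $y$, with multiplicity $m$ at $c_0$, is then a domain from $x^0$ to $y^0$ of index $\mu(D)+2m$. Subtracting $mV'_{n+1}$ gives a domain of index $\mu(D)$ with monomial $z^D$. All other domains from $x^0$ to $y^0$ arise by adding multiples of $V'_{n+1}-H'_a$ and $V'_{n+1}-H'_{n+1}$, which have index $0$. So the monomials of domains from $x^0$ to $y^0$ are
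\begin{equation}\label{eq:mon}
z^D(u/h)^s(v/h')^t\qquad(s,t\in\Z),
\end{equation}
with index $\mu(D)$. The same holds from $x^1$ to $y^1$. From $x^0$ to $y^1$ they are multiplied by $u$, and from $x^1$ to $y^0$ by $v$, and in these two cases the index is $\mu(D)+1$.

If \eqref{eq:mon} is a polynomial, then $s,t\ge0$ and $D\ge\max(s,t)H_a$. Index $1$ then forces $s=t=0$ and $D$ to be an empty rectangle. If $u$ times \eqref{eq:mon} is a polynomial, then $s\ge-1$, $t\ge0$ and $D\ge tH_a$. Now $\mu(D)=0$ forces $t=0$, $D=0$, $x=y$ and $s\in\{-1,0\}$. The case of $v$ is symmetric. Therefore
\[
\bar\partial x^0=(\partial_0x)^0+(\lambda_1u+\lambda_2h)x^1,\qquad
\bar\partial x^1=(\partial_1x)^1+(\lambda_3v+\lambda_4h')x^0,
\]
where the integers $\lambda_i$ depend on $x$, and $\partial_0x=\sum c(r)z^ry$ counts empty rectangles of $G$ with integer coefficients, as does $\partial_1$.

Comparing the coefficients of $uv$, $uh'$ and $hv$ in $\bar\partial^2x^0=W'x^0$ gives $\lambda_1\lambda_3=-1$ and $\lambda_1\lambda_4=\lambda_2\lambda_3=1$. After changing the sign of $x^1$ if necessary, the two coefficients are $u-h$ and $-(v-h')$. The equation $\bar\partial^2=W'$ now gives $\partial_0^2=W$ and $\partial_1=-\partial_0$.

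It remains to see that $c$ is a sign assignment, and for this we only need $c(r)=\pm1$. A rectangle of width $1$ is a factor of a column, so the claim holds for it. A rectangle $r$ of width $w>1$ can be followed by a rectangle $r_2$ of width $1$ standing on its upper left corner. The resulting L-shaped domain is also cut into rectangles $r_1',r_2'$ of widths $1$ and $w-1$. So $c(r)c(r_2)=-c(r_1')c(r_2')=\pm1$ by induction. Finally, uniqueness of sign assignments lets us change the signs of pairs $x^0,x^1$ so that $c=\sg$.
\end{proof}

Define an additive map $\rho$ from $2$-chains of $G'$ to $2$-chains of $G$ as follows. It sends $X'$ to the cell $X$, and the other cells of the new column to $0$. Of the two halves of a cell of the split row, one is sent to that cell and the other to $0$. For the cell $X$ we keep the half containing $X$, and for the other cells the half in $H'_a$. All other cells are sent to themselves. Then
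\[
\rho(H'_i)=H_i,\quad\rho(V'_i)=V_i\quad(i\le n),\qquad\rho(H'_{n+1})=\rho(V'_{n+1})=X .
\]
So $\rho$ extends to a cellular homomorphism $\cN'\to\cN$, which is the identity on the first $n$ copies of $J$ and sends $(s,t)$ in the last copy to $(s+t)X$. We obtain a functor $\rho:\cE'\to\cE$. It induces an equivalence $B'\to B$, because it matches the generators $(1,\dots,1)$ in the proof of Lemma~\ref{lem:monoid}. It preserves the multiplicities $O_i$ for $i\le n$ and the $\Xs_k$. On chains it is the identity on $R\subset R'$, and
\[
\rho(u)=1,\qquad\rho(v)=\rho(h')=z_X,\qquad\rho(\theta_{n+1})=0 .
\]

\begin{proposition}\label{prop:stab}
With base states $x_0$ and $x_0^0$, there is a quasi-isomorphism $\rho_!C(G')\to C(G)$ commuting with $T_1,\dots,T_n$, and $\varphi\circ\rho=\varphi'$.
\end{proposition}

\begin{proof}
By \eqref{eq:d}, the complex $\rho_!C(G')$ is obtained from $\partial'$ by substituting $\rho(z_c)T^{\Os(c)}$ for $z_c$ and adding $-\sum_{i\le n}\theta_iT_i$. This operation takes the contractible submodule of Lemma~\ref{lem:stab} to a contractible subcomplex. The quotient has generators $[x^0,j,m]$ and $[x^1,j,m]$, with $j\in\N^n$ and $m\in\N$. Since $\rho(v-h')=0$, it is the mapping cone of
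\[
[x^0,j,m]\longmapsto[x^1,j,m-1]-\rho(h)\,[x^1,j-e_a,m],
\]
whose source is a sum of copies of $C(G)$ indexed by $m$. The restriction of this map to the copies with $m\ge1$ is an isomorphism, being unitriangular with respect to $j_a$. So the projection $[x^0,j,0]\mapsto[x,j]$, killing all other generators, is a quasi-isomorphism. It preserves $\Gamma$-degrees and commutes with $T_1,\dots,T_n$. It preserves homological degrees because, by Lemma~\ref{lem:loc}, the localizations of both sides lie in degree $0$.

The maps $\varphi\circ\rho$ and $\varphi'$ have the same linear part and the same first $\ell$ coordinates. To compare the remaining constants, set the variables of all markings to $0$ and the others to $1$. Lemma~\ref{lem:stab} then identifies the fully blocked homology of $G'$ with two copies of that of $G$, up to an overall shift. If the split row belongs to the $k$-th component, then $A(x^0)=A(x^1)-e_k$. On the other hand, modulo $2$ the fully blocked homology of $G'$ is known to be that of $G$ tensored with a two-dimensional space in Alexander degrees $0$ and $-e_k$ \cite[Section 2]{MOST}. These groups are nonzero and finite-dimensional, so $A(x^1)=A(x)$. As $n_k$ has increased by one, $[x^0,j,0]$ and $[x,j]$ have the same level.
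\end{proof}

Thus $\rho_!\cZ(G')$ is a lift of $C(G)$. Its localization is the constant system $\Sph$, because $B'\to B$ is an equivalence. By the uniqueness in Lemma~\ref{lem:lift},
\[
\rho_!\cZ(G')\simeq\cZ(G).
\]
The equivalence $B'\to B$ matches the classes $e$, since the quasi-isomorphism commutes with the $T_i$. So $\rho_!U_i$ localizes to the zero section, and it corresponds to $U_i$ by Lemma~\ref{lem:U}. Pushing forward to $\cP\times BS^1$ gives $\cY(G')\simeq\cY(G)$, compatibly with the $U_k$. With Lemma~\ref{lem:moves}, this completes the proof of Theorem~\ref{thm:main}.\qed

\section{The lift induced by the Manolescu--Sarkar flow category}\label{sec:MS}

We use only the following features of the construction in \cite[Sections 9 and 14]{MS}. The spectrum $\cX(G)$ is the Cohen--Jones--Segal realization of a framed flow category, and is filtered by subcomplexes according to the levels of its cells.
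\begin{enumerate}
\item[(a)] The objects are the $[x,j]$ with $j_1=0$. The space $\cM([x,j],[y,k])$ is a union of compact spaces $\cM(D)$, one for each nontrivial domain $D\ge0$ from $x$ to $y$ with $\Os(D)=j-k$. Composition maps $\cM(D)\times\cM(D')$ into $\cM(D+D')$.
\item[(b)] The strata of $\cM(D)$ are products $\prod_t\cM_{N^t,\lambda^t}(D^t)$. Here $D=\sum_t(D^t+E^t+F^t)$ with $D^t\ge0$, the chain $E^t$ is a sum of rows, $F^t$ is a sum of columns, and $N^t=\Os(E^t+F^t)$. The $\lambda^t$ are partitions, which will not matter. The spaces $\cM(D)$ are glued only by identifying copies of the same product.
\item[(c)] For an empty rectangle $r$, the space $\cM(r)$ is a point, framed according to a sign assignment.
\item[(d)] For $i\ge2$, the map $U_i:\cX(G)\to\Sigma^2\cX(G)$ collapses the cells with $j_i=0$ and then applies the isomorphism of flow categories $[x,j]\mapsto[x,j-e_i]$, which preserves each $\cM(D)$.
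\end{enumerate}

\begin{lemma}\label{lem:MS}
The complex $\widehat C_1$ has a lift $\cZ_{\mathrm{MS}}$ with $(\varphi\iota_1)_!\cZ_{\mathrm{MS}}\simeq\cX(G)$. For $i\ge2$, the map $U_i$ of \textup{(d)} is induced by a map $\cZ_{\mathrm{MS}}\to\Sigma^2\cZ_{\mathrm{MS}}\langle H_i\rangle$ lifting $T_i$.
\end{lemma}

\begin{proof}
The monoid $\pi_0\cN_1$ consists of the nonnegative $2$-chains avoiding $O_1$, modulo the relations $P+H_i\sim P+V_i$ for $P\ge0$ and $i\ge2$. Label the points of $\cM(D)$ by the class of $D$ in this monoid. On a stratum as in (b), this class is $\sum_t(D^t+\sum_iN^t_iH_i)$, which depends only on the product. So labels are preserved by the gluing. Each morphism space is a finite union of compact spaces $\cM(D)$, so the label is locally constant. By (a), it is additive under composition.

In the realization, the cell $e(g)$ of an object $g$ has in its boundary pieces $\cM(g,g')\times e(g')$. The attaching map projects these to $e(g')$ and sends the rest to the base point. For an object $\gamma$ of $\cE_1$, let $\cZ_{\mathrm{MS}}(\gamma)$ have one copy $e(m,g)$ of $e(g)$ for each $m\in\pi_0\cN_1$ with $m+\deg g=\gamma$ in $\Gamma$. Attach it by the same rule, sending the part of $\cM(g,g')\times e(g')$ with label $m'$ to $e(m+m',g')$. This is continuous because labels are locally constant, and consistent on overlaps because they are additive. It is a variant of the covers of flow categories in \cite[Section 3.4]{LS}. Adding an element of $\pi_0\cN_1$ to $m$ defines cellular maps, so we obtain a functor on the homotopy category of $\cE_1$, and hence a bounded below $\cE_1$-module.

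By (c), its cellular chain complex is $H_0(K_1)\otimes_{K_1}\widehat C_1$. By Lemma~\ref{lem:monoid}(3) this is quasi-isomorphic to $\widehat C_1$, so $\cZ_{\mathrm{MS}}$ is a lift. The same lemma shows that the successive quotients of its skeleta are sums of suspended free $\cE_1$-modules, one for each object $g$.

Forgetting $m$ maps $\cZ_{\mathrm{MS}}(\gamma)$ naturally into the subcomplex of $\cX(G)$ of level at most $\varphi(\gamma)$. The adjoint map $(\varphi\iota_1)_!\cZ_{\mathrm{MS}}\to\cX(G)$ is an equivalence on the quotients of skeleta, so it is a filtered equivalence. The maps in (d) preserve labels, which gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MS}]
Both $\cZ_{\mathrm{MS}}$ and $\widehat\cZ(G):=\iota_1^*\cZ(G)$ lift $\widehat C_1$. Their localizations are spectra with homology $\Z$ in degree $0$, that is, spheres. By Proposition~\ref{prop:rigid} and Lemma~\ref{lem:lift}, the two lifts are equivalent.

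The module $\cZ(G)$ vanishes where $O_1(\gamma)<0$, and morphisms of $\cE$ never decrease $O_1$. So the restriction of $\cZ(G)$ to $\{O_1\le0\}$ is left Kan extended from $\cE_1$. The part $j_1\le0$ of $\cX^+(G)=\varphi_!\cZ(G)$ is therefore
\[
(\varphi\iota_1)_!\widehat\cZ(G)\simeq(\varphi\iota_1)_!\cZ_{\mathrm{MS}}\simeq\cX(G).
\]
Theorem~\ref{thm:main} now shows that the filtered homotopy type of $\cX(G)$ is a link invariant. The filtration includes the indices $j_2,\dots,j_\ell$, so the same follows for the hat version and its associated graded.

It remains to treat $U_i$ for $2\le i\le\ell$. By Lemma~\ref{lem:monoid}(2), $\xi$ has a unique trivialization on $\cE_1$ up to homotopy. So our map $U_i$ restricts to a map $\widehat\cZ(G)\to\Sigma^2\widehat\cZ(G)\langle H_i\rangle$ lifting $T_i$. As in the proof of Lemma~\ref{lem:U}, maps with this source and target factor uniquely through the quotient by the cells with $j_i=0$, which is a lift of $\widehat C_1\langle H_i\rangle[2]$. By Lemma~\ref{lem:lift}(1) their homotopy classes form the group $\pi_0\Sph=\Z$, and are detected by linearization. Hence our map agrees with that of Lemma~\ref{lem:MS}.

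For a commutation, the map $f$ of Section~\ref{sec:inv} commutes with $U_i$ over $\cE$, hence over $\cE_1$. For a splitting, $\rho$ preserves $O_1$, so $\rho_!$ commutes with restriction to $\{O_1=0\}$ on modules that vanish where $O_1<0$. The equivalence $\rho_!\cZ(G')\simeq\cZ(G)$ thus also restricts compatibly with $U_i$. Pushing forward along $\varphi\iota_1$ finishes the proof.
\end{proof}

\begin{remark}
In \cite{MS} a cell may contain both an $O$ and an $X$, and it then represents a small unknot. To cover such diagrams, give that cell two variables, one for each marking, on which domains have equal multiplicities. Sections~\ref{sec:alg} and~\ref{sec:complex}, the argument for splittings and the present section apply as before; in a splitting the two variables correspond to the two halves of the cell. One splitting for each such cell leads to an ordinary diagram, so Theorem~\ref{thm:MS} holds in this generality too.
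\end{remark}

\end{document}
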